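\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\tL}{\tilde\Lambda}
\newcommand{\vt}{\vartheta}

\begin{document}

\title{Stable naked singularities from cavity collapse in a relativistic liquid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that weak cosmic censorship fails, within spherical symmetry, for the Einstein--Euler system describing a liquid with pressure $p=c^2(\rho-\rho_0)$. This holds for every sound speed $0<c<1$. We construct a $C^1$-open set of smooth, asymptotically flat data for a hollow shell whose cavity closes in finite time. The pressure remains positive, no shock or trapped sphere forms, and the curvature blows up at the center in view of null infinity. The Lorentz factor of the cavity wall grows like $R^{-2c/(1+c)}$ as its radius $R$ tends to zero.

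We formulate six open conditions on the data. Under these conditions, two derivatives of the Riemann invariants are confined to a trapping region until the time of collapse. We then exhibit data that satisfy all six conditions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Setup and goal}
A self-gravitating perfect fluid with energy density $\rho$, pressure $p$ and four-velocity $U$ is governed by the Einstein--Euler system
\begin{equation}\label{EE}
\mathrm{Ric}-\tfrac12\,\mathrm{Scal}\,\mathbf g=8\pi \mathbf T,\qquad \operatorname{div}\mathbf T=0,\qquad \mathbf T=(\rho+p)U\otimes U+p\,\mathbf g .
\end{equation}
We consider a liquid with constant, subluminal sound speed $c$:
\begin{equation}\label{eos}
p=c^2(\rho-\rho_0),\qquad 0<c<1,\quad \rho_0>0.
\end{equation}
The case $c^2=\frac13$ is the bag model of quark matter.

All solutions in this work are spherically symmetric. As in \cite{C86} we use Bondi coordinates, in which
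\begin{equation}\label{metric}
\mathbf g=-g\bar g\,du^2-2g\,du\,dr+r^2d\Omega^2,\qquad \bar g=(1-\mu)g,\qquad \mu=\tfrac{2m}{r}.
\end{equation}
Here $r$ is the area radius and $m$ is the mass function. The level sets of $u$ are the outgoing light cones from the center, and $u$ is proper time at the center.

The liquid fills a shell $R(u)\le r\le B(u)$, with vacuum on either side. The two walls move with the liquid, and $p=0$ on both. The metric is flat in the cavity $r<R$ and is a Schwarzschild metric for $r>B$. Data are given on the complete cone $u=0$.

Weak cosmic censorship asserts that the maximal development of generic, asymptotically flat data has a complete future null infinity \cite{C99b}. For a fluid, the classical development may end because a shock forms, and this is not regarded as a genuine violation. The relevant question is whether an \emph{open} set of smooth data can produce \emph{unbounded density and curvature}, visible from infinity, before any shock appears. Our goal is to show that this occurs for \eqref{EE}--\eqref{eos}.

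\subsection{Naked singularities and implosions}
\subsubsection{Self-gravitating matter}
For dust, naked singularities form from open sets of spherical data \cite{ES,C84}. Visible shell crossings also occur for fluids whose pressure stays bounded as $\rho\to\infty$ \cite{MYS}. In both cases the pressure is negligible at the singularity.

For the law $p=c^2\rho$, Ori and Piran \cite{OP} found self-similar naked singularities numerically. Guo, Had\v zi\'c and Jang \cite{GHJ} proved their existence for small $c$, and theirs is the closest rigorous result to ours. Computations suggest that these solutions are stable in spherical symmetry \cite{HM}, but we know of no proof. They are unstable under $C^{1,\alpha}$ gravitational perturbations \cite{LLZ}. Recent discussions of the problem include \cite{Y}.

For the scalar field, Christodoulou's examples \cite{C94} have finite regularity. They are unstable under rough perturbations \cite{C99a} and stable in a H\"older class adapted to their regularity \cite{Z}.

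\subsubsection{Fluids without gravity}
Smooth self-similar implosions were constructed in \cite{MRRS} and, in special relativity, in \cite{SWZ}. Cicortas, Rodnianski and Sandine \cite{CRS} showed that the known isentropic Newtonian examples are unstable to shock formation. The radially stable implosions of \cite{CSV} are non-isentropic and have vanishing pressure at the center.

\subsection{Collapsing cavities}
The Newtonian cavity problem goes back to Rayleigh \cite{Ra}. Its compressible version was studied through similarity solutions by Hunter \cite{H} and Lazarus \cite{La}. Relativistic voids were simulated by Vadas \cite{V}. Ahmad, Harada, Nakao and Sharif \cite{AHNS} treated a fast hollow shell as a perturbation of null dust. They found that, for positive pressure, this approximation breaks down before a singularity is reached.

We shall see that the pressure, while slowing down the bulk of the shell, drives its inner wall to the speed of light.

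\section{Outline and main result}\label{outline}
The data consist of two radii $0<R_0<B_0$, together with the velocity and density on $[R_0,B_0]$. We call them \emph{admissible} if these functions are smooth, $p>0$ on $(R_0,B_0)$, $\mu<1$, and the compatibility conditions of all orders hold at both walls (Section \ref{bc}). Two sets of data are $C^1$-close if their radii are close and their fluid variables are $C^1$-close after an affine identification of the intervals.

\begin{theorem}\label{thm}
Let $0<c<1$ and $\rho_0>0$. There is a non-empty, $C^1$-open set of admissible data such that each of them generates a unique solution of \eqref{EE}--\eqref{eos} on $\mathcal M=\{0\le u<u_*\}$, where $u_*<\infty$, with the following properties.
\begin{enumerate}
\item The solution is smooth in the liquid, up to the walls. The pressure is positive between the walls and has non-zero normal derivative on them, and $\mu\le\frac12$. For each $r_1>0$, the fluid variables and their $r$-derivatives are bounded on $\{r\ge r_1\}$.
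\item The cavity collapses: $R(u)/(u_*-u)\to\frac12$ as $u\uparrow u_*$. The Lorentz factor $\Gamma$ of its wall, relative to the center, satisfies
\[\Gamma\,R^{\frac{2c}{1+c}}\to\Gamma_*\in(0,\infty).\]
\item There is $b=b(c)>0$ such that $\rho(u,2R(u))\ge R(u)^{-b}$ for $u$ near $u_*$. If $c^2>\frac15$, then
\[\rho(u,2R(u))\asymp R(u)^{-\frac{2(1+c^2)}{1+c}}.\]
For every $c$, the invariant $\mathrm{Ric}^{ab}\mathrm{Ric}_{ab}=64\pi^2(\rho^2+3p^2)$ is therefore unbounded.
\item Every cone $u=\mathrm{const}<u_*$ reaches future null infinity. The spacetime $\mathcal M$ is the maximal spherically symmetric development of the data, and its future null infinity is incomplete.
\end{enumerate}
\end{theorem}

\begin{remark}
For the bag model the rates are $\Gamma\asymp R^{-(\sqrt3-1)}$ and $\rho\asymp R^{-(4-4/\sqrt3)}$. The threshold $c^2=\frac15$ also appears in the classification of self-similar fluid spacetimes \cite{CC}.
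\end{remark}

\begin{remark}
The singularity is driven by the fluid. With the gravitational terms deleted, the same proof gives stable, shock-free blowup of the density for a liquid shell in Minkowski space. The theorem therefore does not concern versions of cosmic censorship which exclude fluids from the outset \cite{W}.
\end{remark}

\begin{remark}
Stability is proved only among spherically symmetric shells with an empty cavity. By analogy with the Newtonian case \cite{PM}, we do not expect the collapse to remain spherical under general perturbations. In our data the inner wall already moves fast, and we make no claim about cavities released from rest. We also do not study weak continuations beyond $u_*$.
\end{remark}

Section \ref{eqs} derives the equations and describes the strategy, and Section \ref{odesec} treats an auxiliary ODE. Section \ref{conds} lists the conditions (A)--(F) on the data and defines the trapping region. The estimates occupy Sections \ref{layer}--\ref{outer}. Section \ref{conclude} proves the theorem for data satisfying (A)--(F), and Section \ref{data} constructs such data.

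\section{Hollow shells in Bondi coordinates}\label{eqs}
\subsection{The reduced equations}
Let $n=\sqrt{1-\mu}$. The vectors $e_0=(gn)^{-1}\pa_u$ and $e_1=n\pa_r-e_0$ are orthonormal. Define the inward rapidity $\beta$ and the variable $L$ by
\[U=\cosh\beta\,e_0-\sinh\beta\,e_1,\qquad \rho+p=\rho_0e^{(c+1/c)L}.\]
Thus $p$ and $L$ have the same sign. We set
\[z_\pm=\beta\mp L,\qquad W=e^{-2\beta}=e^{-z_+-z_-},\qquad E=\frac{4\pi r^2(\rho+p)}{W},\qquad \Pi=4\pi r^2(\rho-p).\]
The following constants occur throughout:
\[\lambda_\pm=\frac{1\pm c}{1\mp c},\qquad \alpha_\pm=\frac{2c}{1\mp c},\qquad \alpha=\alpha_-<1,\qquad \Delta=\alpha_+-\alpha_-=\frac{4c^2}{1-c^2}.\]
Note that $\lambda_\pm-1=\pm\alpha_\pm$ and $\alpha_+=\lambda_+\alpha_-$.

The $ur$- and $rr$-components of the Einstein equations read
\begin{equation}\label{constr}
\pa_r(r\mu)=E+\Pi,\qquad r\pa_r\log g=\frac{E}{1-\mu},\qquad\text{with } \mu=0,\ g=1\text{ at }r=R.
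\end{equation}
They imply $\pa_r(r\bar g)=g(1-\Pi)$.

Next, let $N=-\sinh\beta\,e_0+\cosh\beta\,e_1$, and write $\nabla_UU=aN$ and $\nabla_NU=\theta N$. The Euler equations are $a=-cN(L)$ and $U(L)=-c(\theta+2U(r)/r)$. The Einstein equations give
\begin{equation}\label{hess}
\nabla^2r(U,U)=-\tfrac m{r^2}-4\pi rp,\qquad \nabla^2r(N,N)=\tfrac m{r^2}-4\pi r\rho,\qquad \nabla^2r(U,N)=0.
\end{equation}
Differentiating $U(r)=-n\sinh\beta$ and $N(r)=n\cosh\beta$, we obtain $U(m)=-4\pi r^2p\,U(r)$ and
\begin{align*}
U(\beta)&=cN(L)+\big(\tfrac m{r^2}+4\pi rp\big)\tfrac{\cosh\beta}{n},\\
N(\beta)&=\tfrac1cU(L)-\tfrac{2n\sinh\beta}{r}+\big(4\pi r\rho-\tfrac m{r^2}\big)\tfrac{\sinh\beta}{n}.
\end{align*}
We add $\pm c$ times the second equation to the first and divide by $(U\pm cN)(u)=(1\mp c)e^\beta/(gn)$. The result is
\begin{equation}\label{zeq}
2\pa_uz_\pm-\bar g(1-\lambda_\pm W)\pa_rz_\pm=\frac{\bar g}{r}\big[\mp\alpha_\pm(1-W)+Q_\pm\big],
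\end{equation}
where
\[Q_\pm=\frac{(\frac\mu2+4\pi r^2p)(1+W)\pm c(4\pi r^2\rho-\frac\mu2)(1-W)}{(1\mp c)(1-\mu)}.\]
We call the characteristics of $z_+$ and $z_-$ \emph{outgoing} and \emph{incoming rays}, respectively. These are sound rays, and the names refer to their motion relative to the liquid.

\subsection{Boundary conditions and local theory}\label{bc}
On both walls we require
\begin{equation}\label{wall}
\tfrac{dr}{du}=-\tfrac12\bar g(1-W),\qquad z_+=z_-.
\end{equation}
Let $P_\pm=r\pa_rz_\pm$. Differentiating the second condition along a wall gives
\begin{equation}\label{comp1}
W(\alpha_+P_++\alpha_-P_-)=-(\alpha_++\alpha_-)(1-W)+Q_+-Q_-.
\end{equation}
The compatibility conditions are $U^j(L)=0$, $j\ge0$, at $R_0$ and $B_0$, with all $u$-derivatives eliminated by the equations. The case $j=1$ is \eqref{comp1}. The $j$th condition prescribes $\alpha_-^j\pa_r^jz_--(-\alpha_+)^j\pa_r^jz_+$ in terms of $\rho_0$, $r$, $\mu$ and the derivatives of $z_\pm$ of lower order at the same point.

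We use the standard local theory for one-dimensional hyperbolic boundary value problems \cite{LY}, in the following form (see \cite{KE} for spherical fluid bodies in another gauge).

\smallskip
\emph{Admissible data launch a unique smooth solution of \eqref{constr}, \eqref{zeq}, \eqref{wall}. It can be continued as long as $R$, $B-R$ and $1-\mu$ stay away from zero, and $B$, $z_\pm$ and $\pa_rz_\pm$ stay bounded.}
\smallskip

To see that this theory applies, map $[R,B]$ affinely onto $[0,1]$. The system is diagonal, and both ends are non-characteristic because $\lambda_-<1<\lambda_+$. At each end exactly one ray enters, and $z_+=z_-$ prescribes its invariant. The coefficients depend smoothly on $R$, $B$, $z_\pm$, the wall values of $z_\pm$, and the integrals $\mu$, $g$. None of these loses a derivative. The usual iteration along characteristics is therefore bounded in $C^1$ and contracts in $C^0$, and higher derivatives obey linear estimates.

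A solution of the reduced equations solves \eqref{EE}. Indeed, by \eqref{constr} the defect in the Einstein equations has the form $Z\,du^2+Z'r^2d\Omega^2$. Then \eqref{hess}, and hence $\operatorname{div}\mathbf T=0$, hold up to multiples of $Z$. The Bianchi identity shows that $\pa_rZ$ and $Z'$ are multiples of $Z$. Finally, $U(m)+4\pi r^2p\,U(r)$ is a non-zero multiple of $Z$, and it vanishes on the inner wall. Hence $Z=Z'=0$.

In particular, $m$ is constant along the outer wall. Since $m$ is continuous and $p=0$ at the walls, the first and second fundamental forms match those of the vacuum regions. The metric is thus $C^{1,1}$ in Gaussian coordinates, and there are no surface layers.

\subsection{Similarity variables}
The equations are invariant under $(u,r,\rho_0)\mapsto(\ell u,\ell r,\ell^{-2}\rho_0)$. We therefore normalize $R_0=1$ and treat $\rho_0$ as a free parameter. Define
\[s=\int_0^u\frac{du'}{2R(u')},\qquad \xi=\frac rR-1,\qquad w(s)=W|_{\xi=0}.\]
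With $'=d/ds$, \eqref{wall} gives $R'=-(1-w)R$. Equation \eqref{zeq} becomes
\begin{equation}\label{sys}
D_\pm z_\pm=F_\pm,\qquad D_\pm=\pa_s+\Lambda_\pm\pa_\xi,
\end{equation}
where
\[\Lambda_\pm=\xi+\lambda_\pm W-w(1+\xi)+J_\pm,\qquad F_\pm=\mp\alpha_\pm\frac{1-W}{1+\xi}+G_\pm.\]
Gravity enters only through
\[J_\pm=-(\bar g-1)(1-\lambda_\pm W),\qquad G_\pm=\frac{\mp\alpha_\pm(\bar g-1)(1-W)+\bar gQ_\pm}{1+\xi}.\]

The speed $\Lambda_-$ changes sign near the wall, so $\pa_sz_-$ does not determine $\pa_\xi z_-$. For this reason we write
\[D_-=X+\tL\pa_\xi,\qquad X=\pa_s-w(1+\xi)\pa_\xi,\qquad \tL=\xi+\lambda_-W+J_-,\]
and we take as gradient variables
\[\psi=\pa_sz_++\alpha,\qquad \varphi=Xz_--\alpha .\]
Then \eqref{sys} reads
\begin{equation}\label{rad}
\pa_\xi z_+=\frac{F_++\alpha-\psi}{\Lambda_+},\qquad \pa_\xi z_-=\frac{F_--\alpha-\varphi}{\tL}.
\end{equation}
In particular, the data determine $\psi$ and $\varphi$ at $u=0$. We also have
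\begin{equation}\label{dW}
-\pa_sW=W\big(\psi+\varphi+w(1+\xi)\pa_\xi z_-\big),\qquad -XW=W\big(\psi+\varphi-w(1+\xi)\pa_\xi z_+\big).
\end{equation}
Now apply $\pa_s$ and $X$ to the two equations in \eqref{sys}. Since $[D_-,X]=-(w\tL+X\tL)\pa_\xi$, we find
\begin{align}
D_+\psi&=\big[-\lambda_+\pa_sW+w'(1+\xi)-\pa_sJ_+\big]\pa_\xi z_++\frac{\alpha_+\pa_sW}{1+\xi}+\pa_sG_+,\label{psieq}\\
D_-\varphi&=S\,\pa_\xi z_-+\alpha\,\frac{w(1-W)-XW}{1+\xi}+XG_-,\label{phieq}
\end{align}
where
\[S=w(1-\lambda_-W-J_-)-\lambda_-XW-XJ_-.\]
These are Riccati equations of the kind used by Lax \cite{Lax} to prove shock formation. We shall show that, for our data, their leading terms are damping.

\subsection{Strategy}
The following heuristics motivate the choices above. Where $\xi$ and $W$ are small and gravity is weak, \eqref{sys} reduces to $D_\pm z_\pm=\mp\alpha_\pm$. This system has simple waves with $z_-=\alpha s+\text{const}$. On the wall $\beta=z_-$, so such a wave has $\Gamma\asymp R^{-\alpha}$. Oren and Sari \cite{OS} observed this structure in ultrarelativistic blast waves: the Riemann invariants are shifted by multiples of $\log r$, and similarity solutions of the second kind are simple waves.

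The variable $\varphi$ measures the deviation from the simple wave. The variable $\psi$ measures the rarefaction emitted by the accelerating wall. In the thin \emph{wall layer} this rarefaction damps $\varphi$, and it weakens as it travels.

At distances comparable to $R$ the ultrarelativistic approximation may fail. However, $\varphi$ and $W\psi$ are both small when the waves arrive in this \emph{transition zone}. The flow there is close to a similarity flow in the variable $r/R$, which we control through an ODE. The remaining \emph{outer zone} is so large that it hardly changes before the collapse.

\section{The similarity ODE along outgoing rays}\label{odesec}
Let $y=W/\xi$. Since $\Lambda_+-\Lambda_-=\bar g(\lambda_+-\lambda_-)W$, equations \eqref{sys} and \eqref{rad} give
\begin{equation}\label{DW}
D_+\log W=-F_+-F_--\bar g(\lambda_+-\lambda_-)W\,\frac{F_--\alpha-\varphi}{\tL}.
\end{equation}
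Suppose that $\varphi=0$ and that gravity is absent. Using $\alpha(\lambda_+-\lambda_-)=\frac{2\Delta}{1+c}$ and $\lambda_--\frac2{1+c}=-1$, we find that the right-hand side equals
\[\Phi=\frac{\Delta}{1+\lambda_-y}\Big[\frac{2y}{1+c}+\frac{(1-y)(1-W)}{1+\xi}\Big].\]
We fix the constants
\[\kappa=\frac{2c^2}{1+c}<1,\qquad \eta=\frac{1-\kappa}6,\qquad C_0=4+\frac{2(\Delta+4)}{\alpha_+},\qquad \delta=\frac1{4(C_0+2)},\]
and we let $0<\xi_0\le1/(2C_0)$ be a small parameter.

\begin{lemma}\label{ode}
Let $\xi(\tau)$ and $W(\tau)$ be positive functions satisfying
\begin{equation}\label{odehyp}
\Big|\frac{d\log\xi}{d\tau}-1-\lambda_+y\Big|\le\eta,\qquad \frac{d\log W}{d\tau}\le\Phi+\eta\Big(\frac y{1+y}+\frac1{1+\xi}\Big).
\end{equation}
There are constants $K=K(c)$ and $A=A(c,\xi_0)\ge1$ with the following properties.
\begin{enumerate}
\item The inequality $y<1$ is preserved as $\tau$ increases.
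\item If $y\le2C_0$ when $\xi=\xi_1\le\xi_0/K$, then $y<1$ once $\xi\ge K\xi_1$.
\item If $y<1$ and $\xi\ge\xi_0$ at $\tau_1$, then $W(\tau)\le AW(\tau_1)$ for $\tau\ge\tau_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $(1+\lambda_+y)(1+\lambda_-y)\ge(2+\lambda_++\lambda_-)y=4y/(1-c^2)$. The first term of $\Phi$ is therefore at most $\kappa(1+\lambda_+y)$, and
\begin{equation}\label{dy}
\frac{d\log y}{d\tau}\le-\frac{1-\kappa}2+\frac{\Delta(1-y)(1-W)}{(1+\lambda_-y)(1+\xi)}.
\end{equation}
The last term vanishes at $y=1$, which proves (1).

If $1\le y\le 2C_0$ and $\xi\le\xi_0$, then $W\le1$ and the last term is non-positive. Hence $\log y$ decreases at a definite rate while $\log\xi$ increases at a bounded rate. This proves (2).

In case (3) the last term is at most $\Delta/(1+\xi)$. Since $d\log\xi/d\tau\ge\frac12$, we have $\int d\tau/(1+\xi)\le2/\xi_0$. By \eqref{dy}, $\int y\,d\tau$ is then bounded in terms of $c$ and $\xi_0$. As $\Phi\le2\Delta y+\Delta/(1+\xi)$, the claim follows from \eqref{odehyp}.
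\end{proof}

\section{Restricting the data}\label{conds}
We first choose $\xi_0$ small in terms of $c$, and then $\eps>0$ small in terms of $c$ and $\xi_0$. Constants denoted by $C$, or implied by $O(\cdot)$, $\lesssim$ and $\asymp$, depend only on $c$ in Sections \ref{conds}--\ref{outer}. Those in $C_*$ and $O_*(\cdot)$ may also depend on $\xi_0$. We use the weights
\[\zeta=\xi+\tfrac14w,\qquad \vt=\min(\zeta,1).\]

\subsection{The conditions (A)--(F)}
We consider admissible data with $R_0=1$ that satisfy the following at $u=0$.
\begin{itemize}
\item[(A)] $w<e^{-1/\eps}$.
\item[(B)] For $r\le3/\eps$ we have $|\varphi|<\frac12\eps\vt^\delta$ and $-\eps\vt^\delta<\psi<2$. If in addition $\xi\ge w$, then $\psi<\eps$.
\item[(C)] $W<2A$ everywhere. For $\xi\le\xi_0$ we have $\lambda_+^{-1/2}w<W<2C_0\zeta$. For $\xi\ge w^{1/4}$ and $r\le3/\eps$ we have $y<1$.
\item[(D)] $B_0>12/\eps$ and $|\beta(B_0)|<\eps$. For $r\ge1/\eps$ we have $|P_\pm|<3\lambda_+$. For $r\ge B_0/2$ we have $|P_+-1|+|P_-+\lambda_+|<\eps$.
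\item[(E)] $L>\eps^{-1/2}$ for $1+\xi_0\le r\le3/\eps$, and $L>\frac12$ for $1/\eps\le r\le B_0/2$.
\item[(F)] $(1+\log B_0)\max E<\eps^3$.
\end{itemize}
These are strict inequalities, on compact intervals, for quantities that depend continuously on the data in $C^1$ and on $\rho_0$. They therefore define an open set.

\subsection{The trapping region}
Let $v=8\lambda_+A^2$. We define the wall layer, the transition zone and the outer zone by
\[\mathcal Z_1=\{0\le\xi\le\xi_0\},\qquad \mathcal Z_2=\{\xi\ge\xi_0,\ r\le\tfrac3\eps-vu\},\qquad \mathcal Z_3=\{\tfrac1\eps+vu\le r\le B\}.\]
The trapping region consists of the following inequalities.
\begin{itemize}
\item[(T1)] In $\mathcal Z_1$: $\ |\varphi|\le\eps\zeta^\delta$, $\ -\frac\Delta4\le\psi\le3$, $\ \lambda_+^{-1/2}w\le W\le2C_0\zeta$.
\item[(T2)] In $\mathcal Z_2$: $\ |\varphi|\le\sqrt\eps$, $\ -\sqrt\eps\le\psi\le4$.
\item[(T3)] In $\mathcal Z_3$: $\ |P_\pm|\le4\lambda_+$.
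\item[(T4)] Everywhere: $\ w\le e^{-1/\eps}$, $\ W\le8A^2$, $\ L\ge-1$, $\ E\le\eps^2$, $\ \int_R^BE\,\frac{dr}r\le\eps^2$.
\end{itemize}
By (A)--(F), they hold strictly at $s=0$. In the rest of this section and in Sections \ref{layer}--\ref{outer}, we assume that they hold on an interval $[0,s_1]$. We show that they then hold strictly there, with constants independent of $s_1$.

Since $R'=-(1-w)R$, we have $u=\int2R\,ds\le3$. The three zones thus cover the liquid, and $r=2/\eps$ lies in $\mathcal Z_2\cap\mathcal Z_3$. We shall often use that $w^{1/4}\le\eps$, and hence $w\lesssim\eps\zeta^{1/2}$.

\subsection{The gravitational terms}
\begin{lemma}\label{grav}
Throughout the liquid, $\mu$, $g-1$, $\bar g-1$, $r\pa_r\mu$ and $r\pa_r\bar g$ are $O_*(\eps^2)$. In $\mathcal Z_1$ we have $\Lambda_+\asymp\tL\asymp\zeta$, and in $\mathcal Z_2$ we have $\Lambda_\pm,\tL\ge\xi/2$. In $\mathcal Z_1\cup\mathcal Z_2$ we have $|\pa_sz_\pm|+\zeta|\pa_\xi z_\pm|\le C_*$ and
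\begin{equation}\label{JG}
|J_\pm|+|\pa_sJ_\pm|+|XJ_\pm|\le\eps\vt^2,\qquad |G_\pm|+|\pa_sG_\pm|+|XG_\pm|\le\frac{\eps\vt}{1+\xi}.
\end{equation}
\end{lemma}
\begin{proof}
Since $L\ge-1$, we have $r^2(\rho_0+\rho+|p|)\lesssim EW\le C_*\eps^2\vt$. Integrating \eqref{constr} gives
\begin{gather*}
(1+\xi)\mu=\int_0^\xi(E+\Pi)\,d\xi',\qquad \log g=\int_0^\xi\frac{E\,d\xi'}{(1-\mu)(1+\xi')},\\
(1+\xi)(\bar g-1)=\int_0^\xi(g-1-g\Pi)\,d\xi'.
\end{gather*}
By (T4), $\mu$ and $g-1$ are $O_*(\eps^2\vt)$, while $\bar g-1=O_*(\eps^2\vt^2)$. By \eqref{constr}, $r\pa_r\mu=O_*(\eps^2)$ and $r\pa_r\bar g=O_*(\eps^2\vt)$. It follows that
\begin{equation}\label{JG0}
J_\pm=O_*(\eps^2\vt^2),\qquad G_\pm=O_*\big(\eps^2\vt/(1+\xi)\big).
\end{equation}
The bounds on the speeds follow, since $\lambda_+W-w\ge(\lambda_+^{1/2}-1)w$ in $\mathcal Z_1$. The bound on the derivatives of $z_\pm$ then follows from \eqref{rad}.

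Consequently $\pa_s\log E$ and $\pa_s\log W$ are $O_*(1)$, while $\pa_s(r^2\rho)$ and $\pa_s(r^2p)$ are $O_*(EW)$. Differentiating the three integrals in $s$ therefore reproduces the same bounds. Thus \eqref{JG0} persists under $\pa_s$ and $\zeta\pa_\xi$. As $w(1+\xi)\lesssim\zeta$, it also persists under $X$. Taking $\eps$ small gives \eqref{JG}.
\end{proof}

In particular, all rays have $|dr/du|<v$. Traced backward, they cannot leave $\mathcal Z_1\cup\mathcal Z_2$ through its outer edge, nor $\mathcal Z_3$ through its inner edge.

\section{The wall layer}\label{layer}
All estimates in this section are made in $\mathcal Z_1$.

\subsection{The radial profile and the motion of the wall}
\begin{lemma}\label{radial}
We have $w\le W\le C_0\zeta$, $\ \Lambda_+\ge\frac12(\xi+\alpha_+W)$ and $\pa_\xi L\gtrsim1/\zeta$.
\end{lemma}
\begin{proof}
Since $F_++\alpha=-\Delta+O(\zeta)$ and $F_--\alpha=O(\zeta)$, \eqref{rad} gives
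\begin{equation}\label{rad1}
\pa_\xi z_+=-\frac{\Delta+\psi+O(\zeta)}{\Lambda_+}<0,\qquad \pa_\xi z_-=-\frac\varphi{\tL}+O(1)=O(\zeta^{\delta-1}).
\end{equation}
Hence $\Lambda_+\pa_\xi\log W$ and $2\Lambda_+\pa_\xi L$ both equal $\Delta+\psi+O(\zeta^\delta)$. For small $\xi_0$ this lies in $[\frac\Delta2,\Delta+4]$. We obtain the claim for $L$, and also $W\ge w$. The latter gives the lower bound on $\Lambda_+$. It follows that $\pa_\xi W\le2(\Delta+4)/\alpha_+$, and so $W\le C_0\zeta$.
\end{proof}

On the wall, $\pa_sz_+=\pa_sz_-=\alpha+\varphi+w\pa_\xi z_-$. Therefore
\begin{equation}\label{wlaw}
-\frac{w'}w=2\alpha+O(\eps w^\delta),\qquad \psi|_{\xi=0}=2\alpha+O(\eps)\in(0,2).
\end{equation}
In particular $w$ decreases, and $\int w\,ds\lesssim w(0)$. Combining \eqref{wlaw} with Lemma \ref{radial} gives
\begin{equation}\label{Dzeta}
D_+\zeta\ge\tfrac12\xi+\big(\tfrac12\Delta-O(\eps)\big)w\gtrsim\zeta,\qquad D_-\zeta\ge\tfrac12\xi-\tfrac74w\ge\tfrac12\zeta-2w .
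\end{equation}
By the first inequality, the integral of $\zeta^\delta$ along an outgoing ray is at most a constant times the final value of $\zeta^\delta$.

\subsection{The outgoing wave}
\begin{lemma}\label{psilem}
We have $-C\eps\zeta^\delta\le\psi\le2+C\eps$. Moreover, $q:=1+\lambda_+y$ satisfies $q^2\ge\Delta$.
\end{lemma}
\begin{proof}
By \eqref{dW} and \eqref{rad1}, $-\pa_sW=W(\psi+O(\eps\zeta^\delta))$. Thus \eqref{psieq} takes the form
\begin{equation}\label{psi1}
D_+\psi=-\big(\Delta+\psi+O(\zeta)\big)\frac{\lambda_+W\psi}{\Lambda_+}+\big(\Delta+\psi+O(\zeta^\delta)\big)\frac{2\alpha w}{\Lambda_+}+O(\eps\zeta^\delta).
\end{equation}
The sum of the first two terms is positive when $\psi\le0$. It is negative when $\psi\ge2$, because $W\ge w$ and $\alpha<1$. Each outgoing ray starts on the wall or on the initial cone, and there $-\eps\zeta^\delta<\psi<2$. Integrating the error term with the help of \eqref{Dzeta} gives the bounds on $\psi$.

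The second claim is trivial if $\Delta\le1$, so let $\Delta>1$. By \eqref{JG} we have $\Lambda_+\le\xi(q+2\xi)$. At any point where $q=\sqrt\Delta$, it follows that
\[\xi\pa_\xi\log y\ge\frac{\Delta-C\zeta^\delta}{\sqrt\Delta+2\xi}-1>0.\]
Since $q\to\infty$ as $\xi\downarrow0$, the function $q$ never descends to $\sqrt\Delta$.
\end{proof}

The next lemma says that the emitted wave is weak when it leaves the layer. Working with the product $W\psi$ allows us to treat all values of $c$ at once.

\begin{lemma}\label{weak}
We have $W|\psi|\lesssim\eps\zeta^{1/2}$.
\end{lemma}
\begin{proof}
Where $\psi\le0$, this follows from Lemmas \ref{radial} and \ref{psilem}. Where $\xi\le\sqrt w$, we have $W\lesssim\zeta\lesssim w^{1/4}\zeta^{1/2}$. It remains to show that $Y:=y\psi\le C\eps$ for $\xi\ge\sqrt w$.

We work in the region $w\le\xi\le\xi_0$, where $y\le2C_0$. There, by \eqref{DW},
\[D_+\log W=\Delta+O(\xi^\delta),\qquad D_+\log\xi=\Lambda_+/\xi=q+O(w/\xi+\xi).\]
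Together with \eqref{psi1}, these give
\[D_+Y=\Big[\frac\Delta q-q-\frac{\lambda_+Y}q+O(\xi^\delta)\Big]Y+O\Big(\frac w\xi+\eps\xi^\delta\Big).\]
Let $t=1+\log(\xi/w)$, so that $D_+t\asymp1$. Since $q^2\ge\Delta$, there are constants $c_1,C_1>0$ such that, wherever $Y\ge0$,
\[D_+Y\le-c_1Y^2+C_1\xi^\delta Y+C_1(e^{-t}+\eps\xi^\delta).\]
We may assume $C_1\ge2C_0$.

Follow an outgoing ray from its entry into the region, and let $I=\int\xi^\delta ds\lesssim1$. The function $\tilde Y=e^{-C_1I}Y-C_1\eps(1+I)$ satisfies
\[D_+\tilde Y\le-c_1\tilde Y^2+C_1e^{-t}\qquad\text{wherever }\tilde Y\ge0.\]
At the entry point, either $t=1$ and $\tilde Y\le C$, or $u=0$ and $\tilde Y\le0$ by (B). For a large constant $C_2$, the function $C_2/t$ is a strict supersolution that dominates $\tilde Y$ at entry. Hence $Y\le C(1/t+\eps)$. If $\xi\ge\sqrt w$, then $t\ge1/(2\eps)$, and the claim follows.
\end{proof}

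\subsection{The incoming wave}
\begin{lemma}\label{philem}
We have $|\varphi|\le\frac12\eps\zeta^\delta$.
\end{lemma}
\begin{proof}
By \eqref{rad1}, the term $-w(1+\xi)W\pa_\xi z_+$ in \eqref{dW} lies in $[0,Cw]$. Lemmas \ref{psilem} and \ref{weak} then give
\[|XW|+|S|\lesssim\eps\zeta^{1/2},\qquad S\ge\tfrac12w-C\eps\zeta^{1+\delta}.\]
Since $\tL\le(C_0+2)\zeta$, equation \eqref{phieq} and the definition of $\delta$ yield
\[D_-\varphi=-\frac S{\tL}\,\varphi+O(\eps\zeta^{1/2}),\qquad \frac S{\tL}\ge\frac{2\delta w}\zeta-C\eps .\]
By \eqref{Dzeta}, the coefficient $d=S/\tL+\delta D_-\log\zeta$ satisfies $d\ge\delta/4$. As $\delta\le\frac14$, we have
\[D_-(\zeta^{-\delta}\varphi)=-d\,\zeta^{-\delta}\varphi+O(\eps\xi_0^{1/4}).\]
Now $\Lambda_-<0$ at $\xi=0$ and $\Lambda_->0$ at $\xi=\xi_0$. Incoming rays traced backward thus remain in $\mathcal Z_1$ until $u=0$. Condition (B) gives $\zeta^{-\delta}|\varphi|\le\max(\frac12\eps,C\eps\xi_0^{1/4})$, which equals $\frac12\eps$ for small $\xi_0$.
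\end{proof}

We conclude that (T1) holds strictly. Also, by Lemma \ref{radial}, $L>0$ for $0<\xi\le\xi_0$, and
\begin{equation}\label{Lbig}
L|_{\xi=\xi_0}\ge C^{-1}\log(\xi_0/w)>\eps^{-1/2}.
\end{equation}

\section{The transition zone}\label{trans}
\begin{lemma}\label{Wlem}
In $\mathcal Z_2$ we have $W\le2A^2$.
\end{lemma}
\begin{proof}
Consider the part of $\mathcal Z_1\cup\mathcal Z_2$ where $\xi\ge\sqrt w$. By \eqref{DW}, Lemma \ref{grav} and the bounds on $\varphi$,
\[D_+\log\xi=1+\lambda_+y+O(\eps),\qquad D_+\log W=\Phi+O_*(\sqrt\eps)\Big(\frac y{1+y}+\frac1{1+\xi}\Big).\]
Thus \eqref{odehyp} holds along outgoing rays, with $\tau=s$.

Trace such a ray backward from $\mathcal Z_2$ until it meets $\xi=\sqrt w$ or $u=0$. If $\xi\le w(0)^{1/4}$ at that point, then $y\le2C_0$ there, and Lemma \ref{ode}(2) applies. Otherwise the point lies on $u=0$, and $y<1$ there by (C). In either case $y<1$ and $W<2A$ at the first point of the ray in $\mathcal Z_2$. The claim follows from Lemma \ref{ode}(3).
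\end{proof}

\begin{lemma}\label{Z2lem}
In $\mathcal Z_2$ we have $|\varphi|\le C_*\eps$, $\ -C_*\eps\le\psi\le2+C_*\eps$ and $L>0$.
\end{lemma}
\begin{proof}
Let $H=W\psi$. By Lemma \ref{grav}, $\pa_\xi z_\pm=O_*(1/\xi)$. It follows that $D_+z_\pm=O_*(1/\xi)$. By \eqref{dW}, both $\pa_sW$ and $XW$ are $O_*(|H|+|\varphi|+w)$. Equations \eqref{psieq} and \eqref{phieq} now give
\begin{equation}\label{lin}
|D_-\varphi|+|D_+\psi|+|D_+H|\le C_*\Big(\frac{|\varphi|+|H|+\eps}\xi+w\Big).
\end{equation}

Along both families of rays, $d\xi/ds\ge\xi/2$. They enter $\mathcal Z_2$ at $\xi=\xi_0$ or at $u=0$. There $|\varphi|+|H|\le C_*\eps$, by Lemmas \ref{weak} and \ref{philem} or by (B). Let $f(x)$ be the supremum of $|\varphi|+|H|$ over $\mathcal Z_2\cap\{\xi\le x\}$. Integrating \eqref{lin} gives
\[f(x)\le C_*\eps+C_*\int_{\xi_0}^xf(\xi)\,\frac{d\xi}{\xi^2}.\]
Gronwall's inequality yields $f\le C_*\eps$.

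Returning to \eqref{lin}, we see that $\psi$ changes by $O_*(\eps)$ along outgoing rays. Its bounds then follow from Lemma \ref{psilem} and (B). Likewise $L$ changes by $O_*(1)$ along these rays, so $L>0$ by \eqref{Lbig} and (E).
\end{proof}

Hence (T2) holds strictly. We next show that gravity becomes weaker toward the center.

\begin{lemma}\label{Elem}
Let $\sigma=\frac{c(1-c)}{1+c}$. For $R\le r\le2/\eps$ we have $E(u,r)\le C_*(\eps r)^\sigma E(u,2/\eps)$.
\end{lemma}
\begin{proof}
With $\nu_\pm=(1\mp c)^2/(2c)$, the definition of $E$ gives
\[\pa_\xi\log E=\frac2{1+\xi}+\nu_-\pa_\xi z_--\nu_+\pa_\xi z_+ .\]
In $\mathcal Z_1$, \eqref{rad1} bounds this from below by $-C\zeta^{\delta-1}$, whose integral is bounded. In $\mathcal Z_2$, \eqref{rad} and Lemma \ref{Z2lem} give
\[\xi\pa_\xi z_-=-\alpha+O_*(\eps+1/\xi),\qquad \xi\pa_\xi z_+=\alpha-\psi+O_*(\eps+1/\xi).\]
Now $2-(\nu_++\nu_-)\alpha=2\sigma$ and $\psi\ge-C_*\eps$. Hence $\pa_\xi\log E\ge\sigma/\xi-C_*/\xi^2$ in $\mathcal Z_2$. Integrating from $r$ to $2/\eps$ proves the lemma.
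\end{proof}

\section{The outer zone}\label{outer}
\begin{lemma}\label{Z3lem}
In $\mathcal Z_3$ we have
\[z_\pm(u,r)=z_\pm(0,\min(r,B_0))+O_*(\eps),\qquad |P_\pm|\le3\lambda_++C_*\eps.\]
Moreover, $L>0$ for $r<B$, and $\pa_rL<0$ at $r=B$.
\end{lemma}
\begin{proof}
Consider \eqref{zeq} and the equation obtained from it by applying $r\pa_r$. By (T3), (T4) and Lemma \ref{grav}, the $u$-derivatives of $z_\pm$ and $P_\pm$ along the corresponding rays are $O_*(1/r)$. Since $r\ge1/\eps$ and $u\le3$, these quantities change by $O_*(\eps)$. So does $\log r$, both along rays and along the outer wall.

Outgoing rays in $\mathcal Z_3$ start on the initial cone. By (D), on the outer wall we thus have $z_-=z_+=O_*(\eps)$ and $P_+=1+O_*(\eps)$. Then \eqref{comp1} gives $P_-=-\lambda_++O_*(\eps)$ there. Incoming rays start on this wall or on the initial cone, so the first two claims follow.

For $r\ge\frac23B_0$ the same argument gives $r\pa_rL=-\frac12(1+\lambda_+)+O_*(\eps)<0$. As $L=0$ at $r=B$, we get $L>0$ for $\frac23B_0\le r<B$. For $r\le\frac23B_0$, conditions (D) and (E) give $L>\frac12\log\frac32$ initially. Positivity there follows from the first claim.
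\end{proof}

In $\mathcal Z_3$ it follows that $W\le4A$ and $E\le2\max E(0,\cdot)$. Lemma \ref{Elem} and (F) now give
\[\sup_rE+\int_R^BE\,\frac{dr}r\le C_*(1+\log B_0)\max E(0,\cdot)\le C_*\eps^3<\eps^2.\]
We have also shown that $w\le w(0)$, $W\le4A^2$ and $L\ge0$ everywhere. Thus (T3) and (T4) hold strictly.

\section{Concluding argument}\label{conclude}
Let the data satisfy (A)--(F). By Sections \ref{layer}--\ref{outer} and continuity, (T1)--(T4) hold as long as the solution exists. On bounded $s$-intervals, $R$ and $w$ stay away from zero by \eqref{wlaw}. The functions $z_\pm$ and $\pa_rz_\pm$ then stay bounded, $B=B_0+O_*(1)$, and $\mu\le\frac12$. By Section \ref{bc}, the solution exists for all $s\ge0$. This corresponds to $0\le u<u_*$, where $u_*\le3$.

\subsection{Regularity}
The statements about $p$ and $\mu$ in part (1) of Theorem \ref{thm} were proved above. For $\xi\ge\xi_0$ we have $|P_\pm|\le C_*$, and $z_\pm$ are bounded in $\mathcal Z_3$. Since $R\to0$, the bounds on $\{r\ge r_1\}$ follow.

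\subsection{The rates}
By \eqref{wlaw}, $w$ decays exponentially in $s$. Integrating \eqref{wlaw} and $R'=-(1-w)R$ shows that $e^{2\alpha s}w$ and $e^sR$ have positive limits. Since $\Gamma=(1+w)/(2\sqrt w)$ and $dR/du=-\frac12(1-w)$, we obtain part (2).

The functions $z_\pm$ change by $O_*(1)$ between $\xi=\xi_0$ and $\xi=1$. Hence \eqref{Lbig} gives
\[L|_{\xi=1}\ge C^{-1}\log(1/w)-C_*,\]
which is the first claim in part (3).

Now let $c^2>\frac15$, that is, $\Delta>1$. Lemmas \ref{radial} and \ref{psilem} bound $y$ above and below by positive constants at $\xi=\xi_0$. Thus $\beta=O_*(1)$ at $\xi=1$. By \eqref{rad1}, $z_-=-\frac12\log w+O_*(1)$ there. It follows that $L=z_--\beta$ differs from $\alpha\log(1/R)$ by a bounded amount at $\xi=1$. As $(c+1/c)\alpha=2(1+c^2)/(1+c)$, part (3) is proved.

\subsection{The causal structure}
For $r>B$ the metric is a Schwarzschild metric, and $g=g(u)$ lies in $[1,2]$. Each cone $u=\text{const}$ extends to $r=\infty$. It reaches null infinity at the retarded time $\int_0^ug\,du'\le2u_*$.

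Consider the ingoing radial light rays of unit Killing energy that start far out on the initial cone. Their affine lengths in $\mathcal M$ remain bounded as the starting radius tends to infinity. This is incompleteness of future null infinity in the sense of \cite{C99b}.

It remains to prove maximality. The center is a timelike geodesic of length $u_*$. Suppose that it had an endpoint in a $C^{1,1}$ extension of $\mathcal M$. The sphere $(u,2R(u))$ is joined to the center by light rays of affine length $\int_0^{2R}g\,dr\le4R$, normalized in the parallel frame of the center. These spheres would therefore converge to the endpoint. This contradicts part (3), since the curvature of a $C^{1,1}$ metric is locally bounded.

The center thus cannot be prolonged. Every point of a spherically symmetric development lies on an outgoing cone from the center, so $\mathcal M$ is maximal. This proves part (4).

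Theorem \ref{thm} now follows once we show that (A)--(F) can be satisfied.

\section{Concrete data verifying conditions (A)--(F)}\label{data}
We first construct a profile for $\rho_0=0$, so that $g=\bar g=1$ and $J_\pm=G_\pm=0$. We then switch on gravity.

\subsection{The inner part}
Fix $w=w_0<e^{-1/\eps}$. Let $\chi$ be smooth, with $0\le\chi\le1$, $\chi(0)=1$, and $\chi=0$ on $[\frac12,\infty)$. Prescribe
\[\varphi=0,\qquad \psi=(2\alpha-\alpha_+w_0)\,\chi(\xi/w_0),\]
and solve \eqref{rad} as an ODE in $\xi$, starting from $z_\pm=-\frac12\log w_0$. At $\xi=0$ this gives $P_-=-\alpha_+$ and $\alpha_+w_0P_+=\alpha-\alpha_+(1-w_0)-\psi$. The value of $\psi$ has been chosen so that \eqref{comp1} holds.

The proof of Lemma \ref{radial} uses only \eqref{rad}. It shows that the solution exists on $[0,\xi_0]$, with $w_0\le W\le C_0\zeta$ and $\pa_\xi L\gtrsim1/\zeta$.

For $\xi\ge\sqrt{w_0}$ we have $\psi=0$. Define $\tau$ by $d\xi/d\tau=\Lambda_+$. Comparing \eqref{rad} with \eqref{DW}, we find
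\[\frac{d\log\xi}{d\tau}=1+\lambda_+y+O(\sqrt{w_0}),\qquad \frac{d\log W}{d\tau}=\Phi+w_0(1+\xi)\pa_\xi z_-\le\Phi,\]
where we used $\pa_\xi z_-<0$. Lemma \ref{ode} gives $y<1$ for $\xi\ge K\sqrt{w_0}$, and $W\le A$ throughout. In particular, the solution exists up to $r=3/\eps$.

For $\xi\ge\xi_0$, \eqref{rad} gives $\xi\pa_\xi z_\pm=\pm\alpha+O_*(1/\xi)$. Hence $|P_\pm|<2$ on $[1/\eps,3/\eps]$, and
\[L\ge C^{-1}\eps^{-1}-C_*\log(1/\eps)>\eps^{-1/2}\qquad\text{for }1+\xi_0\le r\le3/\eps.\]

\subsection{The outer part}
On $[B_0/2,B_0]$ we set
\[z_+=\log(r/B_0),\qquad z_-=-\lambda_+\log(r/B_0).\]
Then $W\le1$ on this interval, and $L(B_0/2)>\frac12$. At $B_0$ we have $z_+=z_-=0$, and \eqref{comp1} holds.

The set $\{L>\frac12,\ W<2A\}$ is open and convex in the $(z_+,z_-)$-plane. It contains the states at $r=3/\eps$ and at $r=B_0/2$. If $B_0$ is large enough, we can join the two pieces smoothly within this set while keeping $|P_\pm|<3\lambda_+$.

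The resulting profile satisfies (A)--(E) and the compatibility conditions of orders $0$ and $1$. It has $L>0$ between the walls and $\pa_rL\ne0$ on them.

\subsection{Switching on gravity}
Keep this profile fixed and let $\rho_0>0$ be small. Constants may now depend on the profile. Its mass $M=m(B_0)$ is proportional to $\rho_0$, and \eqref{comp1} is violated only by $O(\rho_0)$.

Using the values $\mu(1)=0$ and $\mu(B_0)=2M/B_0$, we solve the compatibility conditions recursively for the Taylor coefficients of $z_+$ at the two walls. By Borel's lemma, these coefficients are realized by a modification of $z_+$ near the walls, of size $O(\rho_0)$ in $C^1$.

This modification changes $m(B_0)/\rho_0$ by $O(\rho_0)$. By \eqref{constr}, the derivative of $m(B_0)/\rho_0$ is positive when a non-negative bump is added to $L$ at fixed $\beta$. We can therefore restore the value $M$ by adding to $L$ an interior bump with a coefficient of size $O(\rho_0)$.

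The data so obtained are admissible, and they converge in $C^1$ to the fixed profile as $\rho_0\to0$. For small $\rho_0$ they satisfy (A)--(E). They also satisfy (F), since $E=O(\rho_0)$. Rescaling gives such data for any prescribed $\rho_0>0$. This completes the proof of Theorem \ref{thm}. \qed

\begin{thebibliography}{99}
\bibitem{AHNS} Z. Ahmad, T. Harada, K. Nakao, M. Sharif, \emph{High-speed collapse of a hollow sphere of type I matter}, arXiv:0811.1634.
\bibitem{CC} B. J. Carr, A. A. Coley, \emph{A complete classification of spherically symmetric perfect fluid similarity solutions}, Phys. Rev. D 62 (2000).
\bibitem{CSV} J. Chen, S. Shkoller, V. Vicol, \emph{Smooth and stable Euler implosions}, arXiv:2605.00808.
\bibitem{C84} D. Christodoulou, \emph{Violation of cosmic censorship in the gravitational collapse of a dust cloud}, Comm. Math. Phys. 93 (1984).
\bibitem{C86} D. Christodoulou, \emph{The problem of a self-gravitating scalar field}, Comm. Math. Phys. 105 (1986).
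\bibitem{C94} D. Christodoulou, \emph{Examples of naked singularity formation in the gravitational collapse of a scalar field}, Ann. of Math. 140 (1994).
\bibitem{C99a} D. Christodoulou, \emph{The instability of naked singularities in the gravitational collapse of a scalar field}, Ann. of Math. 149 (1999).
\bibitem{C99b} D. Christodoulou, \emph{On the global initial value problem and the issue of singularities}, Class. Quantum Grav. 16 (1999).
\bibitem{CRS} S. Cicortas, I. Rodnianski, E. Sandine, \emph{Instability of self-similar implosions for the compressible Euler equations}, arXiv:2611.07762.
\bibitem{ES} D. M. Eardley, L. Smarr, \emph{Time functions in numerical relativity: marginally bound dust collapse}, Phys. Rev. D 19 (1979).
\bibitem{GHJ} Y. Guo, M. Had\v zi\'c, J. Jang, \emph{Naked singularities in the Einstein--Euler system}, Ann. PDE 9 (2023).
\bibitem{HM} T. Harada, H. Maeda, \emph{Convergence to a self-similar solution in general relativistic gravitational collapse}, Phys. Rev. D 63 (2001).
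\bibitem{H} C. Hunter, \emph{On the collapse of an empty cavity in water}, J. Fluid Mech. 8 (1960).
\bibitem{KE} S. Kind, J. Ehlers, \emph{Initial-boundary value problem for the spherically symmetric Einstein equations for a perfect fluid}, Class. Quantum Grav. 10 (1993).
\bibitem{Lax} P. D. Lax, \emph{Development of singularities of solutions of nonlinear hyperbolic partial differential equations}, J. Math. Phys. 5 (1964).
\bibitem{La} R. B. Lazarus, \emph{Self-similar solutions for converging shocks and collapsing cavities}, SIAM J. Numer. Anal. 18 (1981).
\bibitem{LLZ} J. Li, T. Li, X.-P. Zhu, \emph{Instability of naked singularities of perfect fluid under $C^{1,\alpha}$ gravitational perturbations}, arXiv:2609.23357.
\bibitem{LY} T.-T. Li, W.-C. Yu, \emph{Boundary Value Problems for Quasilinear Hyperbolic Systems}, Duke University Mathematics Series V, 1985.
\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel, \emph{On the implosion of a compressible fluid I, II}, Ann. of Math. 196 (2022).
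\bibitem{MYS} H. M\"uller zum Hagen, P. Yodzis, H.-J. Seifert, \emph{On the occurrence of naked singularities in general relativity II}, Comm. Math. Phys. 37 (1974).
\bibitem{OS} Y. Oren, R. Sari, \emph{Discrete self-similarity in ultra-relativistic type-II strong explosions}, arXiv:0910.3552.
\bibitem{OP} A. Ori, T. Piran, \emph{Naked singularities and other features of self-similar general-relativistic gravitational collapse}, Phys. Rev. D 42 (1990).
\bibitem{PM} M. S. Plesset, T. P. Mitchell, \emph{On the stability of the spherical shape of a vapor cavity in a liquid}, Quart. Appl. Math. 13 (1956).
\bibitem{Ra} Lord Rayleigh, \emph{On the pressure developed in a liquid during the collapse of a spherical cavity}, Phil. Mag. 34 (1917).
\bibitem{SWZ} F. Shao, D. Wei, Z. Zhang, \emph{Self-similar imploding solutions of the relativistic Euler equations}, arXiv:2403.11471.
\bibitem{V} S. L. Vadas, \emph{Numerical evolution of general relativistic voids}, arXiv:hep-ph/9303295.
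\bibitem{W} R. M. Wald, \emph{Gravitational collapse and cosmic censorship}, arXiv:gr-qc/9710068.
\bibitem{Y} W. Yang, \emph{Are visible singularities in stellar collapse driven by matter?}, arXiv:2612.43857.
\bibitem{Z} W. Zheng, \emph{Nonlinear stability of continuously self-similar naked singularities for the Einstein-scalar field equations I: main results}, arXiv:2605.16235.
\end{thebibliography}

\end{document}
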